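\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Pp}{\mathsf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\ONE}{{\bf 1}}
\newcommand{\dv}{\mathop{\rm div}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}

\title{Transport asymptotics for small diffusion in a planar Gaussian flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We study a planar Hamiltonian flow perturbed by white noise of intensity $\eps$. The Hamiltonian is a smooth Gaussian field with rapidly decaying correlations. We prove that the effective diffusivity is at least $\eps^{2/3+o(1)}$, far above the order $\eps$ known for periodic cellular flows, and that it nevertheless tends to zero. For fields with a nonnegative kernel, including the Bargmann--Fock field, it is at most a positive power of $\eps$. No unproved property of percolation is assumed.
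\end{abstract}

\section{Introduction}
The passage of a weakly perturbed trajectory by one unstable equilibrium was described in~\cite{Kifer} and, more precisely, in~\cite{B08}. The latter work was aimed at motion through many saddles, a program continued in~\cite{B11} and~\cite{BCP}. When the saddles fill the plane, the basic large-scale quantity is the effective diffusivity $\sigma^2(\eps)$, the limiting variance of the displacement per unit time. For periodic Hamiltonian flows with a connected network of separatrices, Koralov~\cite{Koralov} proved that $\sigma^2(\eps)\sim C\eps$; see also \cite{Childress} and~\cite{FP94}.

This law requires all saddles of the network to have the same energy. For a random Hamiltonian their energies differ, and transport is governed by percolation of level sets. Gruzinov, Isichenko and Kalda \cite{GIK},\cite{IK} predicted that $\sigma^2(\eps)$ is then of order $\eps^{6/13}$. Fannjiang and Papanicolaou~\cite{FP97} derived this law from variational principles, assuming unproved properties of continuum percolation. For the standard model, a smooth Gaussian Hamiltonian with short-range correlations, we know of no unconditional result on the rate beyond the general bounds $\eps^2\le\sigma^2(\eps)\le\eps^2+C\eps^{-2}$, see~\cite{AM}. These do not decide whether $\sigma^2(\eps)$ tends to zero, or whether randomness speeds up transport compared with the periodic case. (Recent work such as~\cite{ABK} concerns long-range correlations and superdiffusion.)

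We answer both questions. For the Bargmann--Fock field, for example, we prove that
\[
\eps^{2/3+o(1)}\le\sigma^2(\eps)\le\eps^{\alpha}
\]
for some $\alpha>0$. We do not prove the value $6/13$. It involves critical exponents that are not known for Gaussian level sets.

Both bounds come from one identity: $\sigma^2$ is essentially the standard deviation of the Hamiltonian when area is measured in harmonic coordinates. For the upper bound we show that short closed streamlines enclose little of this area. For the lower bound we show that a thin band between streamlines carries little of it, unless its saddles form large clusters.

The model and the theorem are in Section~\ref{sec:main}. Section~\ref{sec:harmonic} introduces harmonic coordinates, and Section~\ref{sec:area} contains the deterministic area estimates. They are combined in Section~\ref{sec:proof}. Two probabilistic lemmas are proved in Section~\ref{sec:aux}.

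\section{The setting and the main result}\label{sec:main}
We write $Q_t=[-t,t]^2$ and $p^\perp=(-p_2,p_1)$. Let $\xi$ be white noise on $\R^2$, and let $q\not\equiv0$ be a real Schwartz function invariant under the symmetries of the square $Q_1$. The Hamiltonian is the smooth stationary Gaussian field
\[
H=q*\xi .
\]
The choice $q(x)=e^{-|x|^2}$ gives a multiple of the Bargmann--Fock field. With a Wiener process $W$ independent of $\xi$, consider
\[
dX_\eps(t)=-(\nabla H)^\perp(X_\eps(t))\,dt+\eps\, dW(t),\qquad X_\eps(0)=0 .
\]
The generator is $\dv(a\nabla\,\cdot\,)$, where $ap=\kappa p+Hp^\perp$ and $\kappa=\eps^2/2$.

We use the following homogenization theorem, see \cite{Oel}, \cite{FK}, \cite[Chapter~11]{KLO}, \cite{Fehrman}. For $i=1,2$ there is a unique stationary square integrable gradient field $\nabla F_i$ with
\begin{equation}\label{eq:cell}
\E\nabla F_i=e_i,\qquad \dv(a\nabla F_i)=0 .
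\end{equation}
The map $F=(F_1,F_2)$ is called the system of harmonic coordinates. The matrix $\bar a$ with columns $\E[a\nabla F_i]$ satisfies $p\cdot\bar ap=\kappa\E|\nabla(p\cdot F)|^2$. For almost every $H$, the process $s^{-1/2}X_\eps(st)$ converges in law, as $s\to\infty$, to a Brownian motion with covariance $\bar a+\bar a^{T}$.

The law of $H$ is invariant under the symmetries of the square and under $H\mapsto-H$. So $\bar a$ commutes with these symmetries, and $\bar a=DI$ for a number $D=D(\kappa)>0$. The limiting covariance is $\sigma^2(\eps)I$, where $\sigma^2(\eps)=2D$.

Let $\theta(n)$ be the infimum of those $k>0$ for which
\[
\Pp\{\text{a path in }\{H\ge k\}\text{ joins }Q_n\text{ to }\partial Q_{2n}\}\le c_0 .
\]
Here $c_0>0$ is a small absolute constant, fixed in Section~\ref{sec:aux}. Two known results control $\theta$. By~\cite{MRV}, for each $k>0$ the probability that $\{H\le k\}$ crosses the $n$-dilate of a given rectangle lengthwise tends to $1$ as $n\to\infty$. By~\cite{MV}, if $q\ge0$, the same holds with $k=n^{-c}$ for some $c>0$. Four such crossings form a circuit around $Q_n$ in $Q_{2n}$, so
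\begin{equation}\label{eq:theta}
\theta(n)\to0,\qquad\text{and}\qquad \theta(n)\le n^{-c}\ \text{ for large $n$ if }q\ge0 .
\end{equation}

\begin{theorem}\label{th:main}
Let $\beta\in(0,1)$. There is a constant $C$ such that the following holds for all sufficiently small $\eps$.
\begin{enumerate}
\item $\sigma^2(\eps)\ge\eps^{2/3+\beta}$.
\item For every integer $n\in[\eps^{-\beta},\eps^{-1}]$,
\[
\sigma^2(\eps)\le C\bigl(\theta(n)+\eps^{1-\beta}n\bigr).
\]
In particular, $\sigma^2(\eps)\to0$ as $\eps\to0$.
\item If $q\ge0$, then $\sigma^2(\eps)\le\eps^\alpha$ for some $\alpha=\alpha(q)>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part~1 uses no critical percolation theory. A particle travels a distance $L=\eta^2/\kappa$ while it diffuses across the band $\{|H|<\eta\}$; this is the boundary layer balance of \cite{Childress} and~\cite{GIK}. On the way it meets about $\eta L$ saddles of the band. Our argument works as long as $\eta L\ll1$, that is, up to $\eta\approx\kappa^{1/3}$.
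\end{remark}

\begin{remark}
It is expected that $\theta(n)=n^{-3/4+o(1)}$. Part~2 would then give $\sigma^2\le\eps^{3/7-o(1)}$. The gap between $3/7$ and $6/13$ appears because we bound the length of a streamline of diameter $n$ by about $n^2$, while the predicted length is $n^{7/4}$.
\end{remark}

\section{Harmonic coordinates}\label{sec:harmonic}
We first make the coefficients bounded. Let $\Psi_M$ be a smooth, bounded, odd, $1$-Lipschitz function equal to the identity on $[-M,M]$. Replace $H$ in the definition of $a$ by $h=\Psi_M(H)$. The facts stated above about $F$ and $\bar a$ remain true. Testing~\eqref{eq:cell} against $\nabla F_i-e_i$ gives $\kappa^2\E|\nabla F_i-e_i|^2\le\E H^2$. Hence, for $\kappa\le1$ and uniformly in $M$,
\begin{equation}\label{eq:apriori}
\E|\nabla F|^2\le C\kappa^{-2}.
\end{equation}
As $M\to\infty$, every weak limit of $\nabla F_i$ solves~\eqref{eq:cell} for $H$, and the mean fluxes converge. By uniqueness, the truncated value of $D$ converges to the original one. It is therefore enough to prove bounds that are uniform over all sufficiently large $M$. From now on $a$, $F$ and $D$ refer to $h$.

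The field $a\nabla F_i$ is divergence-free, so it equals $(\nabla G_i)^\perp$ for a smooth function $G_i$. Thus
\begin{equation}\label{eq:G}
\nabla G_i=h\nabla F_i-\kappa(\nabla F_i)^\perp,\qquad \E\nabla G_i=-De_i^\perp .
\end{equation}
We put $G=(G_1,G_2)$ and
\[
J=\det\nabla F,\qquad w^s=sF-G\quad(s\in\R),\qquad \Ec(U)=\kappa\int_U|\nabla F|^2 .
\]
Then $|J|\le|\nabla F|^2$ and $\E\,\Ec(U)=2D|U|$. By~\eqref{eq:G},
\begin{equation}\label{eq:w}
|\nabla w^s|^2=\bigl((h-s)^2+\kappa^2\bigr)|\nabla F|^2,\qquad
\det\nabla w^s=\bigl((h-s)^2+\kappa^2\bigr)J .
\end{equation}

\begin{lemma}\label{lm:identity}
With probability 1, $J\ge0$. Moreover, $\E J=1$ and
\[
D^2=\kappa^2+\E[h^2J].
\]
\end{lemma}

The identity is a form of the planar duality of \cite{Dykhne} and~\cite{Milton}; averages weighted by $J$ appear in the study of the Hall effect in~\cite{BMM}. The positivity of $J$, and the argument for it given below, are due to Alessandrini and Nesi \cite{AN1},\cite{AN2}.

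\medskip
Proof. The mean of the determinant of two stationary square integrable gradient fields is the determinant of their means. For $F$ this gives $\E J=1$. For $G=-w^0$ it gives $\E[(h^2+\kappa^2)J]=D^2$.

For $p\ne0$, the map $\Phi=(p\cdot G,p\cdot F)$ has Jacobian $\kappa|\nabla(p\cdot F)|^2$, so it is quasiregular. By the ergodic theorem, the maps $(\Phi(tx)-\Phi(0))/t$ have locally bounded energy and converge, as $t\to\infty$, to the invertible linear map $x\mapsto(-Dp^\perp\cdot x,\,p\cdot x)$. Quasiregular maps with bounded distortion and energy are equicontinuous, so the convergence is locally uniform. Hence $\Phi$ is proper and has degree one. A nonconstant quasiregular map of the plane is the composition of an entire function with a homeomorphism, see~\cite{AIM}. Therefore $\Phi$ is injective.

Given $x\ne y$, choose $p\ne0$ orthogonal to $G(x)-G(y)$. Then $p\cdot F(x)\ne p\cdot F(y)$. So $F$ is injective and $J$ does not change sign. Since $\E J=1$, ergodicity gives $J\ge0$. \hfill$\Box$

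\medskip
Our geometric estimates will fail in rare regions, and we must show that $|\nabla F|^2$ does not concentrate there. Let $q_t(x)=q(x)\chi(x/t)$, where $\chi$ is a smooth cutoff supported in the unit disc and equal to $1$ near $0$. For a small fixed $b>0$, put
\begin{equation}\label{eq:V}
r=\lceil\kappa^{-b}\rceil,\qquad K=r^3,\qquad V=q_r*\xi .
\end{equation}
The field $V$ on a set is determined by $\xi$ on the $r$-neighborhood of that set. We write $O(\kappa^\infty)$ for a quantity bounded by $C_m\kappa^m$ for every $m$, uniformly in $M$.

\begin{lemma}\label{lm:rare}
Let $1\le R\le1/\kappa$. Let $\Bc$ be an event determined by $V$ on $Q_R$, with $\Pp(\Bc)=O(\kappa^\infty)$. Put $\Bc'=\Bc\cup\{\sup_{Q_R}|H-V|>\kappa^2\}$. Then
\[
\E\Bigl[\ONE_{\Bc'}\int_{Q_R}(1+h^2)|\nabla F|^2\Bigr]=O(\kappa^\infty).
\]
\end{lemma}

The proof is postponed to Section~\ref{sec:aux}.

\section{The area between streamlines}\label{sec:area}
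This section is deterministic: $h,F,G$ are fixed, $J\ge0$, and $V$ is any smooth function. A \emph{cell} is a closed unit square of the integer grid, and $dl$ denotes arc length. We work in a square $Q$ in which
\begin{itemize}
\item[(A)] $|V|,\ |\nabla V|,\ |\nabla^2V|\le K$ and $|h-V|\le\kappa^2$.
\end{itemize}
By Sard's theorem, almost every $s$ is a regular value of $V$. For such $s$, apply the divergence theorem on $\{V<s\}$ to $\nabla V$ multiplied by a cutoff function. For every cell $c$ at distance at least $1$ from the complement of $Q$, we get
\begin{equation}\label{eq:flux}
\int_{c\cap\{V=s\}}|\nabla V|\,dl\le CK .
\end{equation}
Let $U$ be covered by $m$ such cells, and put
\[
\zeta_U(s)=\int_{U\cap\{V=s\}}|\nabla w^s|\,dl .
\]
By~\eqref{eq:w} and (A), $|\nabla w^s|\le2\kappa|\nabla F|$ on $\{V=s\}$. The Cauchy--Schwarz inequality, \eqref{eq:flux} and the coarea formula give
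\begin{equation}\label{eq:zeta}
\int\zeta_U(s)^2ds\le CKm\kappa^2\int\!\!\int_{U\cap\{V=s\}}\frac{|\nabla F|^2}{|\nabla V|}\,dl\,ds\le CKm\kappa\,\Ec(U).
\end{equation}
Thus $w^s$ varies little along streamlines of level $s$. We combine this with Green's formula: for a bounded domain $U$ with piecewise smooth boundary,
\begin{equation}\label{eq:green}
\int_U\bigl((h-s)^2+\kappa^2\bigr)J=\oint_{\partial U}w_1^s\,dw_2^s .
\end{equation}
On each closed boundary curve, a constant may be subtracted from $w^s$ without changing the right-hand side.

\begin{lemma}\label{lm:closed}
Let $N\ge2$ and $k\ge\kappa$, and let (A) hold in $Q_{3N}$. Suppose that every component of $\{|V|>k\}$ that meets $Q_N$ is contained in $Q_{2N}$. Then
\[
\int_{Q_N\cap\{|h|>4k\}}h^2J\le\frac{CKN^2\kappa}{k}\,\Ec(Q_{2N}).
\]
\end{lemma}

Proof. For a regular $s\in(k,2k)$, let $U$ be the union of the components of $\{V>s\}$ that meet $Q_N$. Its boundary consists of closed curves in $Q_{2N}\cap\{V=s\}$. Each contributes to~\eqref{eq:green} at most the squared length of its image under $w^s$. So the right-hand side of~\eqref{eq:green} is at most $\zeta_{Q_{2N}}(s)^2$. The set $Q_N\cap\{h>4k\}$ is contained in $U$, and $h-s\ge h/2$ on it. Now use $J\ge0$, average over $s$, and apply~\eqref{eq:zeta}. The set $\{h<-4k\}$ is treated in the same way. \hfill$\Box$

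\medskip
We turn to a thin band around the zero level. Let $A$ be a large absolute constant, and put
\begin{equation}\label{eq:param}
\gamma=K^{-2},\quad \eta=\kappa^{1/3}K^{-A},\quad L=\eta^2/\kappa,\quad R=\lceil K^AL\rceil .
\end{equation}
We assume that $K$ is large and $L\ge K^A$. The notation $x\lesssim y$ means $x\le K^Cy$, where $C$ is an absolute constant that does not depend on $A$. Only finitely many such constants occur, and $A$ is chosen larger than all of them.

Let $B=\{|V|<\eta\}$ and $Z=\{V=0\}\cap Q_R$. A point is \emph{steep} if $|\nabla V|\ge\gamma$ there. The \emph{weight} of a subset of $Z$ is the length of its steep part. A \emph{junction} is a cell in $Q_R$ containing a critical point of $V$ at which $|V|\le\eta$. Two junctions are \emph{neighbors} if they are at distance at most $10$, or if an arc of $Z$ of weight at most $5L$ passes within distance $5$ of both. A \emph{cluster} is a connected component of the resulting graph. We assume (A) in $Q_{2R}$, together with two more conditions.
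\begin{itemize}
\item[(B)] Zero is a regular value of $V$ in $Q_{2R}$. Every connected subset of $Q_{2R}$ of diameter at least $1$ contains a point where $|\nabla V|\ge2\gamma$.
\item[(C)] Every cluster has at most $K$ junctions.
\end{itemize}
Conditions (A) and (B) have the following consequences.

(i) The gradient line of $V$ through a steep point of $B$ crosses $B$ within distance $4\eta/\gamma$, and $|\nabla V|\ge\gamma/2$ on this crossing. By (B), every part of a gradient line contained in $B$ therefore has diameter less than $1$. Let $\Nc$ be the closed $3$-neighborhood of the union of the junctions. If $x\in(B\cap Q_{R-5})\setminus\Nc$, the gradient line through $x$ cannot accumulate at a critical point while it stays in $B$. So it crosses $B$ completely and meets $Z$ at one point $\pi(x)$. The map $\pi$ is continuous, and $|\pi(x)-x|<1$.

(ii) By~\eqref{eq:flux}, the part of $Z$ in one cell has weight $\lesssim1$. By (B), an arc of diameter at least $1$ has weight at least $\gamma/K$. Hence an arc of weight at most $5L$ meets $\lesssim L$ cells. Also, at most $\lesssim1$ disjoint arcs join the $5$-neighborhood of a given cell to the complement of its $7$-neighborhood.

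For a steep point $y\in Z$, let $T_y$ be the crossing of $B$ by the gradient line through $y$, and let
\[
\delta(y)=\int_{T_y}|\nabla F|\,dl .
\]
We shall cut $B$ along finitely many of the curves $T_y$. The components of the remaining open set are called \emph{pieces}. Each cut has two sides, and each side borders one piece.

\begin{lemma}\label{lm:cuts}
The cuts can be chosen so that
\begin{equation}\label{eq:cuts}
\sum_{\text{\rm cuts }T_y}\delta(y)^2\lesssim\Ec(Q_{2R})/\eta,
\end{equation}
and every piece that meets $Q_L$ lies in $Q_{R-5}$, meets $\lesssim L$ cells, and is bordered by $\lesssim1$ sides of cuts.
\end{lemma}

Proof. Along the curves $T_y$, the flow of $\nabla V/|\nabla V|^2$ changes lengths by a factor of at most $2$ in time $\eta$, because $\eta K/\gamma^2$ is small. By the Cauchy--Schwarz inequality and the coarea formula,
\[
\int_{\text{steep }y\in Z}\delta(y)^2\,dl(y)\lesssim\eta\int_{Q_{2R}}|\nabla F|^2=\frac\eta\kappa\,\Ec(Q_{2R}).
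\]
On each component of $Z$, mark off as many consecutive arcs of weight $L$ as possible. In the second, fourth, \dots\ of these arcs, choose a steep point $y$ at which $\delta(y)^2$ is at most its average over the steep part of the arc, and cut along $T_y$. Since $\kappa L=\eta^2$, we obtain~\eqref{eq:cuts}.

The chosen points divide $Z$ into \emph{links}. Every link has weight at most $5L$, and a link with both ends on cuts has weight at least $L$. By (i), a path in $(B\cap Q_{R-5})\setminus\Nc$ that avoids the cuts is projected by $\pi$ into a single link.

Take a point of $Q_L$ in a piece, and let $P$ be its component in the intersection of that piece with the interior of $Q_{R-5}$. If $P$ avoids $\Nc$, it lies within distance $1$ of one link.

Suppose that $P$ meets $\Nc$, and consider the junctions whose $3$-neighborhoods meet $P$. A path in $P$ passes from one such neighborhood to the next either directly or along a single link. So these junctions belong to one cluster, and by (C) there are at most $K$ of them. From any $x\in P\setminus\Nc$, follow a path in $P$ until it first meets $\Nc$. This shows that the link containing $\pi(x)$ passes within distance $5$ of one of these junctions. By (ii), only $\lesssim1$ such links leave the $7$-neighborhood of that junction.

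In both cases $P$ meets $\lesssim L$ cells. Since $P$ is connected and $R\ge K^AL$, it stays away from $\partial Q_{R-5}$. So $P$ is the whole piece.

Each side of a cut that borders $P$ is an end of a link contained in $P$. This link has both ends on cuts, so its weight is at least $L$, and by (ii) it does not fit in the $7$-neighborhood of a cell. We have seen that there are $\lesssim1$ such links. \hfill$\Box$

\medskip
The next lemma is the main step of the lower bound. Its proof needs no information on the behavior of $F$ near the critical points.

\begin{lemma}\label{lm:band}
Under (A), (B) and (C),
\[
\int_{Q_L\cap\{|h|\le\eta/5\}}J\lesssim\Ec(Q_{2R})/\eta .
\]
\end{lemma}

Proof. Fix a piece $P$ that meets $Q_L$. Let $m\lesssim1$ be the number of sides of cuts that border it, and let $\delta$ be the sum of $\delta(y)$ over these sides. Put
\[
\bar\zeta=\frac1\eta\int_{-\eta}^\eta\zeta_P(s)\,ds,\qquad
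\Delta=\eta\delta+\bigl(\eta\,\Ec(P)\bigr)^{1/2}.
\]
By~\eqref{eq:zeta} and Lemma~\ref{lm:cuts}, $\bar\zeta^2\lesssim\kappa L\,\Ec(P)/\eta=\eta\,\Ec(P)$, so $\bar\zeta\lesssim\Delta$. We shall prove that
\begin{equation}\label{eq:piece}
\int_{P\cap\{|V|\le\eta/4\}}J\lesssim\Delta^2/\eta^2\le2\delta^2+2\Ec(P)/\eta .
\end{equation}
The lemma follows by summing over the pieces and using~\eqref{eq:cuts}.

\emph{Comparison of cuts.} To a side of the cut $T_y$ we attach the affine function
\[
a_y(s)=w^s(y)=sF(y)-G(y).
\]
By~\eqref{eq:w}, for $|s|\le\eta$ the total variation of $w^s$ along $T_y$ is at most $3\eta\delta$.

For a regular $s\in(-\eta,\eta)$, the set $P\cap\{V=s\}$ consists of closed curves and of arcs that match the $m$ sides in pairs. If two sides, on $T_y$ and $T_{y'}$, are matched at level $s$, then
\begin{equation}\label{eq:match}
|a_y(s)-a_{y'}(s)|\le6\eta\delta+\zeta_P(s).
\end{equation}
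Call a pair \emph{frequent} if it is matched for a set of levels of measure at least $\eta/(10(m+1)^2)$. On $[-\eta,\eta]$, the supremum of the norm of an affine function is at most $C\eta/|S|$ times its average over any subset $S$. So~\eqref{eq:match} gives $|a_y-a_{y'}|\lesssim\Delta$ on $[-\eta,\eta]$ for a frequent pair.

Chains of frequent pairs divide the sides into \emph{classes}. Since $m\lesssim1$, the same bound holds for any two sides in one class.

\emph{Choice of four levels.} The levels at which some pair that is not frequent is matched have measure at most $\eta/20$. So do the levels at which $\zeta_P>20\bar\zeta$. Outside these two sets we choose regular values
\[
s_0\in(-\eta,-\tfrac34\eta),\quad s_1\in(-\tfrac12\eta,-\tfrac14\eta),\quad
s_2\in(\tfrac14\eta,\tfrac12\eta),\quad s_3\in(\tfrac34\eta,\eta).
\]
Put $c_j=\eta/\prod_{i\ne j}(s_i-s_j)$. Then $|c_j|\le C\eta^{-2}$, and $\sum_jc_jf(s_j)=0$ for every quadratic polynomial $f$. The function
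\[
S(x)=\sum_{j=0}^3c_j(x-s_j)_+^2
\]
is a quadratic B-spline. It is nonnegative, vanishes outside $[s_0,s_3]$, and is at least an absolute positive constant on $[-\eta/4,\eta/4]$. As $J\ge0$, it suffices to bound $\int_PS(V)J$.

Let $P_j=P\cap\{s_j<V<s_3\}$ for $j=0,1,2$. By (A), $(V-s_j)^2$ differs from $(h-s_j)^2+\kappa^2$ by at most $2\kappa^2$ on $P$. Also $\kappa^2\eta^{-2}\int_PJ\le\Ec(P)/\eta$, since $\kappa\le\eta$. Hence~\eqref{eq:green} gives
\begin{equation}\label{eq:spline}
\int_PS(V)J\le\sum_{j=0}^2c_j\oint_{\partial P_j}w_1^{s_j}\,dw_2^{s_j}+C\,\Ec(P)/\eta .
\end{equation}

\emph{The boundary terms.} A component of $\partial P_j$ is either a closed level curve, or a closed curve made of level arcs and parts of sides of cuts. In the second case all these sides are in one class, by the choice of the levels.

On each component we subtract a constant from $(F,G)$. In the first case it is the value of $(F,G)$ at one point of the curve. In the second case it is the value at the point $y$ of one fixed cut of the class. This does not change~\eqref{eq:spline}. On each curve of level $s_3$, we use the same constant for $j=0,1,2$.

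After the subtraction, $|w^{s}|\lesssim\Delta$ on the sides of cuts for all $|s|\le\eta$, and the total variation of $w^s$ on them is at most $3\eta\delta$. For $j=0,\dots,3$, the total variation of $w^{s_j}$ on the curves of level $s_j$ is at most $20\bar\zeta$, and therefore $|w^{s_j}|\lesssim\Delta$ on them. So the parts of $\partial P_j$ on the cuts and on level $s_j$ contribute $\lesssim\Delta^2/\eta^2$ to~\eqref{eq:spline}.

The part on level $s_3$ is the same oriented set of curves for $j=0,1,2$. The form $w_1^s\,dw_2^s$ is a quadratic polynomial in $s$, so
\[
\sum_{j=0}^2c_j\,w_1^{s_j}\,dw_2^{s_j}=-c_3\,w_1^{s_3}\,dw_2^{s_3}.
\]
Thus this part also contributes $\lesssim\Delta^2/\eta^2$. This proves~\eqref{eq:piece}. \hfill$\Box$

\section{Proof of the main result}\label{sec:proof}
We return to $r$, $K$ and $V$ defined in~\eqref{eq:V}, and take $M\ge K+1$. The next lemma shows that the assumptions of Section~\ref{sec:area} are typical. It is proved in Section~\ref{sec:aux}.

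\begin{lemma}\label{lm:typical}
Let $0<b\le1/10$. Each of the following statements fails with probability $O(\kappa^\infty)$.
\begin{enumerate}
\item On $Q_{1/\kappa}$ we have $|V|,|\nabla V|,|\nabla^2V|\le K$ and $|H-V|\le\kappa^2$. In particular, (A) holds there.
\item Every component of $\{|V|>k\}$ that meets $Q_N$ is contained in $Q_{2N}$. Here $N=Kn$, and the estimate is uniform over integers $n\in[r,\kappa^{-1/2}]$ and numbers $k\ge\theta(n)+2\kappa^2$.
\item Conditions (B) and (C) hold, provided that $b<1/(30A)$.
\end{enumerate}
\end{lemma}

Proof of Theorem~\ref{th:main}. For Part~1, take $b<1/(30A)$ and use the parameters~\eqref{eq:param}. For small $\kappa$ we have $L\ge K^A$ and $2R\le1/\kappa$. Apply Lemma~\ref{lm:band} on the event where (A), (B) and (C) hold. On its complement use $J\le|\nabla F|^2$ and Lemmas~\ref{lm:rare} and~\ref{lm:typical}. Taking expectations and dividing by $|Q_L|$, we get
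\[
\E\bigl[J\ONE_{\{|h|\le\eta/5\}}\bigr]\le K^{3A}D/\eta+O(\kappa^\infty).
\]
By Lemma~\ref{lm:identity},
\[
\E\bigl[J\ONE_{\{|h|>\eta/5\}}\bigr]\le25D^2/\eta^2 .
\]
The two left-hand sides add up to $1$. Therefore, for small $\kappa$,
\[
D\ge\tfrac12\eta K^{-3A}=\tfrac12\kappa^{1/3}K^{-4A}\ge\kappa^{1/3+13Ab}.
\]
Since $b$ is arbitrarily small and $\kappa=\eps^2/2$, Part~1 follows.

For Part~2, take $b=\beta/10$, $N=Kn$ and $k=\theta(n)+\eps^{1-\beta}n$. For small $\eps$ we have $r\le n$, $3N\le1/\kappa$ and $\kappa KN^2\le k^2$. Lemmas~\ref{lm:closed}, \ref{lm:rare} and~\ref{lm:typical} give, in the same way,
\[
\E\bigl[h^2J\ONE_{\{|h|>4k\}}\bigr]\le\frac{CKN^2\kappa}{k}\,D+O(\kappa^\infty)\le CkD+O(\kappa^\infty).
\]
By Lemma~\ref{lm:identity},
\[
D^2\le\kappa^2+16k^2+CkD+O(\kappa^\infty).
\]
As $k\ge\eps$, this implies $D\le Ck$, which is the stated bound.

Finally, take $\beta=1/4$ and $n=\lceil\eps^{-1/2}\rceil$. Then~\eqref{eq:theta} gives $\sigma^2(\eps)\to0$, and also Part~3. \hfill$\Box$

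\section{Auxiliary Lemmas}\label{sec:aux}
Proof of Lemma~\ref{lm:rare}. We use local resampling of the coefficients, a standard device in quantitative homogenization, see~\cite{GO}. We first show that if $t\ge1$ and $Y\ge0$ is determined by $\xi$ on $Q_t$, then
\begin{equation}\label{eq:local}
\E\Bigl[Y\int_{Q_t}|\nabla F|^2\Bigr]\le C\kappa^{-4}t^4\|Y\|_2 .
\end{equation}

Let $\xi'$ equal $\xi$ outside $Q_t$ and be an independent white noise inside it. Primes will denote objects built from $\xi'$. Put
\[
\rho(x)=C_1t\,\bigl(1+\mathop{\rm dist}(x,Q_t)\bigr)^{-2},\qquad
S=\sup_x\frac{|q*(\xi\ONE_{Q_t})(x)|}{\rho(x)} .
\]
Since $q$ is a Schwartz function, the Sobolev inequality on each cell and summation over the cells give $\E S^4\le1/2$, if $C_1\ge1$ is large enough. In particular, $\Pp\{S'\le1\}\ge1/2$. Also $|h-h'|\le(S+S')\rho$ and $\int\rho^2\le Ct^4$.

For $\mu>0$, let $u_\mu$ be the stationary solution of $\mu u_\mu=\dv(a(e_i+\nabla u_\mu))$. It is the unique solution that is uniformly locally bounded in $H^1$, and $e_i+\nabla u_\mu\to\nabla F_i$ in mean square as $\mu\to0$. The difference $u=u_\mu-u_\mu'$ solves
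\[
\mu u-\dv(a\nabla u)=\dv\bigl((a-a')(e_i+\nabla u_\mu')\bigr).
\]
The vector field on the right is in $L^2(\R^2)$. By uniqueness, $u$ is the Lax--Milgram solution, so $\kappa\|\nabla u\|_{L^2}\le\|(h-h')(e_i+\nabla u_\mu')\|_{L^2}$. Letting $\mu\to0$ and using $\rho\ge1$ on $Q_t$, we get
\[
\int_{Q_t}|\nabla F|^2\le C\kappa^{-2}(1+S+S')^2\int_{\R^2}\rho^2|\nabla F'|^2 .
\]
Multiply by $Y\ONE_{\{S'\le1\}}$ and take expectations. The variable $S'$ is independent of $(Y,\nabla F)$, and $(Y,S)$ is independent of $\nabla F'$. Together with~\eqref{eq:apriori}, this proves~\eqref{eq:local}.

Now let $V_j=q_{2^jr}*\xi$, so that $V_0=V$. Put
\[
\Delta_j=\sup_{Q_R}|V_{j+1}-V_j|,\qquad Y_0=1+\sup_{Q_R}V^2 .
\]
Then $\Delta_j$ and $Y_0$ are determined by $\xi$ on $Q_{R+2^{j+1}r}$. We have $\|Y_0\|_4\le CR$, and $\|\Delta_j\|_8\le C_mR(2^jr)^{-m}$ for every $m$. Since
\[
\sup_{Q_R}|H-V|^2\le\Bigl(\sum_j\Delta_j\Bigr)^2\le2\sum_j2^j\Delta_j^2,
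\]
we obtain
\[
\ONE_{\Bc'}\sup_{Q_R}(1+h^2)\le2\cdot\ONE_\Bc Y_0+8\kappa^{-4}\sum_j2^jY_0\Delta_j^2 .
\]
Apply~\eqref{eq:local} to each term. As $r\ge\kappa^{-b}$ and $R\le1/\kappa$, the sum is $O(\kappa^\infty)$. \hfill$\Box$

\medskip
Proof of Lemma~\ref{lm:typical}. Part~1 follows from Gaussian tail bounds on each cell and a union bound. Indeed, the derivatives of $q_r$ are bounded in $L^2$ uniformly in $r$, and those of $q-q_r$ are $O(\kappa^\infty)$ in $L^2$.

For Part~2, call $z\in n\Z^2$ bad if a path in $\{V>k\}$ joins $z+Q_n$ to $z+\partial Q_{2n}$. By Part~1 and the definition of $\theta$, this has probability at most $2c_0$ for small $\kappa$. Since $r\le n$, points at mutual sup-distance greater than $6n$ are bad independently.

A path in $\{V>k\}$ from $Q_N$ to $\partial Q_{2N}$ produces a self-avoiding path of $m\ge cK$ bad points, with diagonal steps allowed. From a given starting point there are at most $8^m$ such lattice paths. Each consists of bad points with probability at most $(2c_0)^{m/169}$. We fix $c_0$ so that $8(2c_0)^{1/169}\le1/2$. The total probability is then at most $CK^22^{-cK}=O(\kappa^\infty)$. The same applies to $-V$.

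We turn to Part~3. The spectral measure of $H$ has a density. So the values and gradients of $H$ at finitely many distinct points form a nondegenerate Gaussian vector. For small $\kappa$, the corresponding densities for $V$ are therefore bounded, uniformly over compact sets of distinct points. In particular, zero is almost surely a regular value of $V$, by Bulinskaya's lemma.

Suppose that the bounds of Part~1 hold, and that $|\nabla V|<2\gamma$ on a connected set of diameter at least $1$ containing a point $x_0$. This set meets every circle of radius less than $1/2$ around $x_0$, and $|\nabla V|\le3\gamma$ on its $\gamma/K$-neighborhood. Fix $m$. Using $m$ separated annuli around $x_0$, we find a set of measure at least $c_m(\gamma/K)^m$ of $m$-tuples of points with the following properties: they lie within distance $1$ of the cell containing $x_0$, their mutual distances are at least $1/(10m)$, and $|\nabla V|\le3\gamma$ at each of them.

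For a given cell, the expected measure of such $m$-tuples is at most $C_m\gamma^{2m}$. By Markov's inequality, the event has probability at most $C_m(\gamma K)^m=C_mK^{-m}$ for each cell. As $m$ is arbitrary, (B) fails with probability $O(\kappa^\infty)$.

It remains to prove (C). Under the bounds of Part~1, a critical point with $|V|\le\eta$ is the center of a disc of radius $\sqrt\eta$ on which $|V|\le2K\eta$ and $|\nabla V|\le2K\sqrt\eta$. The expected area of such points in a cell is at most $CK^3\eta^2$. So a given cell is a junction with probability $\lesssim\eta$. Group the cells into square \emph{blocks} of side $r$. A block contains a junction with probability $p\lesssim\eta$.

We explore the cluster of a given cell, inspecting one cell at a time. To inspect a cell means to reveal $\xi$ on its $r$-neighborhood. For each junction found to be in the cluster, we inspect all cells within distance $12$ of it. We then follow the arcs of $Z$ that start within distance $5$ of it, up to weight $5L$, and inspect all cells within distance $6$ of them. This finds all neighbors of the junction.

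Under (A) and (B), property (ii) of Section~\ref{sec:area} shows that one junction requires $\lesssim L$ inspections. Hence there is a deterministic $m\lesssim L$ such that, if (A) and (B) hold and the cluster has more than $K$ junctions, then more than $K$ junctions are found in the first $m$ inspections. They occupy at least $K/r^2=r$ blocks.

Color the blocks with a bounded number of colors, so that blocks of one color are more than $10r$ apart. Say that a block is \emph{approached} when, for the first time, a cell within distance $3r$ of it is about to be inspected. At that moment, the noise that determines $V$ on this block has not been revealed. It is also disjoint from the noise that determines $V$ on the other blocks of the same color. So the blocks of one color, listed in the order of approach, contain junctions independently, each with probability at most $p$.

In $m$ inspections, at most $m$ blocks of each color are approached. If $r$ of the approached blocks contain junctions, then at least $cr$ blocks of one color do. This has probability at most $C(mp)^{cr}$. Finally,
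\[
mp\lesssim L\eta=K^{-3A},
\]
so $mp\le1/2$ by the choice of $A$. A union bound over the starting cell shows that (C) fails with probability $O(\kappa^\infty)$. \hfill$\Box$

\end{document}
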